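\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
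\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Or}{\mathrm O}

\title[Polynomial maps of spheres]{Polynomial maps of spheres: Euler numbers, local indices, quaternionic modules and sums of four squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every homotopy class of self-maps of a sphere contains a polynomial map. This problem goes back to Wood (1968); the remaining case was that of even degrees on even-dimensional spheres, beginning with degree two on $S^2$. We attach a self-dual complex to a section, control it by a local index on a zero scheme, and recover the degree from a real Euler number. Local indices also show that all finitely generated projective modules over the quaternionic coordinate ring of $S^2$ are free. As applications, every continuous self-map of an even-dimensional sphere is a uniform limit of polynomial self-maps, and every non-negative polynomial function on $S^2$ is a sum of four squares of polynomial functions.
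\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A continuous self-map of the unit sphere $S^n\subset\RR^{n+1}$ is determined up to homotopy by its degree. We ask which degrees can be realized by polynomials. Let
\[ A=A_n=\RR[x_1,\dots,x_n,z]/(x_1^2+\dots+x_n^2+z^2-1) \]
be the ring of polynomial functions on $S^n$, and let $M=A^{n+1}$ carry the standard symmetric bilinear form. A \emph{polynomial map} $S^n\to S^n$ is a unit vector of $M$, that is, a solution of
\[ f_1^2+\dots+f_{n+1}^2=1,\qquad f_i\in A. \]
Wood \cite{Wood} showed that all degrees occur when $n$ is odd. Turiel \cite{Turiel} showed that all odd degrees occur when $n$ is even. To our knowledge, no polynomial self-map of non-zero even degree has been found on any even-dimensional sphere; see \cite[Chapter 13]{BCR} for background on the problem. Our main result supplies these maps.

\begin{theorem}[see \S\ref{subsec:degree-two}]\label{thm:degrees}
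For all $n\ge1$ and $d\in\Z$ there is a polynomial map $S^n\to S^n$ of degree $d$.
\end{theorem}

\begin{remark}
For even $n$, the map of degree $\pm2$ is given by one formula, in polynomials of degree at most $6$ (Remark \ref{rmk:explicit}). If denominators without real zeros are allowed, then all degrees were already known to occur \cite{BK87}. The difficulty is to remove the denominator.
\end{remark}

\subsection{Outline of the proof and a quaternionic version}
In outline, our method resembles that of Bachmann and Wickelgren \cite[\S2, \S5.2]{BW}. They compute an Euler number from the self-dual Koszul complex of a section. They show that its class does not depend on the section, localize it on the zero scheme, and compare it with topological Euler numbers. Our argument has the corresponding steps.
\begin{enumerate}
\item A map $F/g\colon S^n\to S^n$ with denominator $g$ gives an isotropic section $\sigma=(F,g)$ of $M\perp\lra{-1}$, and hence a self-dual complex. Its homology is a quadratic space $T(\sigma)$. For $n$ even, the real Euler number of $T(\sigma)$ is $2\deg(F/g)$.
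\item If $T(\sigma)\perp\lra1\cong M$, then $M$ contains a unit vector with complement $T(\sigma)$. The Euler number determines the degree of this vector up to sign.
\item The isometry class of $T(\sigma)\perp\lra1$ depends only on a local index, defined on the zero scheme of $g$.
\item This zero scheme has no real points. For $g=1+z^2$ and a suitable section of degree $\pm2$, we compute the index and find that it is trivial.
\end{enumerate}
The identities of \cite{BW} hold in Grothendieck--Witt groups. Step (2) requires an actual isometry, so we cannot quote their theorems. Instead we define the local index as an orbit under a group of polynomial transformations. The lattice used in step (3) is a neighbour in the sense of Kneser \cite{Kneser}. Step (4) plays the part that strong approximation plays in the arithmetic of quadratic forms.

When $n=2$ there is a quaternionic version of the index, and we can show that it is trivial on every fibre of $z$. Write $\HH$ for Hamilton's quaternions.

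\begin{theorem}[see \S\ref{subsec:free}]\label{thm:free}
Every finitely generated projective module over $\HH\otimes_\RR A_2$ is free.
\end{theorem}

For real coefficients, Barge and Ojanguren \cite{BO} showed that algebraic and topological vector bundles on $S^2$ have the same classification; see also Swan \cite{Swan}. Theorem \ref{thm:free} is the quaternionic counterpart. It fails for the plane, since Ojanguren and Sridharan \cite{OS} found non-free projective modules over $\HH[x,y]$.

\subsection{Applications}
Bochnak and Kucharz \cite{BK22} proved that continuous self-maps of spheres can be approximated by rational maps without real poles. In even dimensions the denominators are unnecessary.

\begin{theorem}[see \S\ref{subsec:approx}]\label{thm:dense}
Let $n\ge2$ be even. Every continuous map $S^n\to S^n$ is a uniform limit of polynomial maps $S^n\to S^n$.
\end{theorem}

We do not decide whether this holds for odd $n\ge3$.

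The \emph{Pythagoras number} of a ring is the least $m\le\infty$ such that every sum of squares is a sum of $m$ squares. Choi, Dai, Lam and Reznick \cite{CDLR} showed that it is finite for affine $\RR$-algebras of dimension one, and infinite for $\RR[x,y]$ and for formally real affine domains of dimension at least three. This left surfaces open in general. Scheiderer \cite{Scheiderer} proved that every non-negative polynomial function on a smooth affine surface with compact real locus is a sum of squares, without a bound on the number of squares. For the sphere we obtain the sharp bound.

\begin{theorem}[see \S\ref{sec:squares}]\label{thm:four}
Every $f\in A_2$ which is non-negative on $S^2$ is a sum of four squares in $A_2$. The Pythagoras number of $A_2$ is $4$.
\end{theorem}

We know of no earlier example of a formally real affine domain of dimension two with finite Pythagoras number. A consequence for ternary forms is given in Corollary \ref{cor:ternary}.

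\subsection{Notation and conventions}
\subsubsection*{Quadratic spaces}
We write $V=\RR^{n+1}=\RR^n\oplus\RR e$, so that $M=V\otimes A$ and the tautological unit vector is $x+ze$. We fix a constant unit vector $a\in\RR^n$. We abbreviate $\lra{m,m}$ to $|m|^2$. A unit vector $v\in M$ defines the reflection
\[ \rho_v(m)=m-2\lra{m,v}v,\qquad \rho_v\in\Or(M). \]

\subsubsection*{Quaternions}
The standard basis of $\HH$ is $1,\qi,\qj,\qk$, and $\HH_0$ is the space of pure quaternions. The reduced norm is $\Nm(q)=q\bar q$. The imaginary unit of $\CC$ is written $\iota$. We identify $\HH\otimes\CC$ with $\mathrm M_2(\CC)$ by
\begin{equation}\label{eq:matrices}
\qi=\begin{pmatrix}0&\iota\\ \iota&0\end{pmatrix},\qquad
\qj=\begin{pmatrix}0&-1\\ 1&0\end{pmatrix},\qquad
\qk=\begin{pmatrix}\iota&0\\ 0&-\iota\end{pmatrix}.
\end{equation}
The unit quaternions then form $\SU(2)$. Modules and ideals over non-commutative rings are left modules and left ideals.

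\section{Euler numbers and local indices of isotropic sections}\label{sec:sections}

In this section $n\ge2$ is even. We carry out steps (1)--(3).

\subsection{The self-dual complex of a section}

\begin{definition}
An \emph{isotropic section} is a pair $\sigma=(F,g)\in M\oplus A$ such that $|F|^2=g^2$, and such that $g$ and the coordinates of $F$ generate the unit ideal. We regard $\sigma$ as an element of $M\perp\lra{-1}$ and form the self-dual complex
\[ 0\to A\xrightarrow{\ \sigma\ }M\perp\lra{-1}\xrightarrow{\ \lra{\sigma,-}\ }A\to0. \]
Its only homology is the quadratic space $T(\sigma)=\sigma^\perp/A\sigma$, of rank $n$.
\end{definition}

A real zero of $g$ would also be a zero of $F$. Hence $g$ has none, and we obtain a smooth map $f_\sigma=F/g\colon S^n\to S^n$.

\begin{remark}
Taking homology does not change the Grothendieck--Witt class of a self-dual complex; compare \cite[\S2.1]{BW}. Here this gives $[T(\sigma)]+\lra1=[M]$ for every $\sigma$. We want to know when this equality comes from an isometry.
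\end{remark}

Consider the following submodules of $M[1/g]$:
\[ M_\sigma=\{m\in M:\lra{m,F}\in gA\},\qquad M(\sigma)=M_\sigma+A\cdot F/g. \]

\begin{lemma}\label{lem:neighbour}
The form on $M(\sigma)$ takes values in $A$, and $M(\sigma)\cong T(\sigma)\perp\lra1$. The real vector bundle on $S^n$ defined by $T(\sigma)$ is $f_\sigma^*TS^n$.
\end{lemma}
\begin{proof}
The first claim follows from the definition of $M_\sigma$ and from $|F/g|^2=1$. So $A\cdot F/g\cong\lra1$ splits off orthogonally. Its complement is the image of
\[ \sigma^\perp=\{(m,s):\lra{m,F}=sg\}\longrightarrow M(\sigma),\qquad (m,s)\mapsto m-sF/g. \]
This map preserves the forms, because $|m-sF/g|^2=|m|^2-s^2$. If $gm=sF$, then $g$ divides $s$, as $F$ is unimodular modulo $g$. So the kernel is $A\sigma$, which proves the second claim. Finally $M(\sigma)[1/g]=M[1/g]$, so the fibre of $T(\sigma)$ at $\xi\in S^n$ is $f_\sigma(\xi)^\perp\subset V$.
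\end{proof}

\begin{proposition}\label{prop:euler}
If $T(\sigma)\perp\lra1\cong M$, then there is a polynomial map $S^n\to S^n$ of degree $\deg f_\sigma$.
\end{proposition}
\begin{proof}
Let $f\in M$ be the image of the generator of $\lra1$. It is a unit vector with $f^\perp\cong T(\sigma)$. By Lemma \ref{lem:neighbour}, $f^*TS^n\cong f_\sigma^*TS^n$. As $S^n$ is connected, the Euler numbers of these bundles agree up to sign. Since $\chi(S^n)=2$, this says $2\deg f=\pm2\deg f_\sigma$. A constant reflection corrects the sign if necessary.
\end{proof}

\subsection{The local index}

\begin{definition}
Let $\sigma=(F,g)$ be an isotropic section, and let $\ell(\sigma)\subset M/gM$ be the isotropic line generated by $F$ on the zero scheme of $g$. The \emph{local index} $\ind_g\sigma$ is the $\Or(M)$-orbit of $\ell(\sigma)$.
\end{definition}

\begin{proposition}\label{prop:independence}
Let $\sigma=(F,g)$ and $\sigma'=(F',g)$ be isotropic sections.
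\begin{enumerate}
\item If $\ell(\sigma)=\ell(\sigma')$, then $M(\sigma)=M(\sigma')$.
\item If $\ind_g\sigma=\ind_g\sigma'$, then $T(\sigma)\perp\lra1\cong T(\sigma')\perp\lra1$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Write $F'=\alpha F+g\beta$, where $\beta\in M$ and $\alpha$ is a unit modulo $g$. Then $M_{\sigma'}=M_\sigma$. Taking norms gives
\[ g^2=\alpha^2g^2+2\alpha g\lra{F,\beta}+g^2|\beta|^2. \]
Hence $g$ divides $\lra{F,\beta}$, that is, $\beta\in M_\sigma$. Therefore $F'/g=\alpha F/g+\beta$ lies in $M(\sigma)$, and $M(\sigma')\subset M(\sigma)$. The other inclusion follows by symmetry.

(2) An element $\gamma\in\Or(M)$ maps $M(\sigma)$ isometrically onto the lattice attached to $(\gamma F,g)$. Now apply (1) and Lemma \ref{lem:neighbour}.
\end{proof}

\begin{example}\label{ex:trivial}
Let $g=1+z^2$, and put
\[ F_0=(1-z^2)a+2ze,\qquad F_1=-2za+(1-z^2)e. \]
Then $|F_0|^2=|F_1|^2=g^2$ and $\lra{F_0,F_1}=0$. Modulo $g$ we have $F_0\equiv2(a+ze)$ and $F_1\equiv-zF_0$. So $\sigma_0=(F_0,g)$ and $(F_1,g)$ are isotropic sections with the same line.

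By Proposition \ref{prop:independence}(1), $M(\sigma_0)$ contains $F_0/g$ and $F_1/g$. It also contains the constant vectors orthogonal to $a$ and $e$. Thus it contains $n+1$ orthonormal vectors. These form a basis, because the form takes values in $A$. Hence
\[ T(\sigma_0)\perp\lra1\cong M. \]
\end{example}

\section{Polynomial self-maps of even-dimensional spheres}

We keep $n\ge2$ even and put $g=1+z^2$. We fix an orthogonal complex structure $J$ on $\RR^n$, so that $\lra{x,Jx}=0$ and $|Jx|^2=|x|^2=1-z^2$.

\subsection{A section of degree two}\label{subsec:degree-two}
Define two elements of $M$ by
\begin{equation}\label{eq:Fv}
F=|x|^2a-2\lra{x,a}x+2ze,\qquad
v=\frac1{\sqrt2}\Bigl(x+\frac g4\bigl(x-\sqrt7\,Jx\bigr)\Bigr)+\frac{zg}2\,e.
\end{equation}

\begin{lemma}\label{lem:index}
We have $|F|^2=g^2$, $|v|^2=1$, and $\rho_v(F)\equiv2(a+ze)\pmod g$. In particular $\sigma=(F,g)$ is an isotropic section, and $\ind_g\sigma=\ind_g\sigma_0$.
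\end{lemma}
\begin{proof}
First, $|F|^2=|x|^4+4z^2=(1-z^2)^2+4z^2=g^2$. Next, using $|x|^2=2-g$ and $z^2=g-1$,
\[ |v|^2=\frac{2-g}2\Bigl(\bigl(1+\tfrac g4\bigr)^2+\tfrac{7g^2}{16}\Bigr)+\frac{(g-1)g^2}4
=\frac{(2-g)(2+g+g^2)+(g-1)g^2}4=1. \]
Modulo $g$ we have $|x|^2\equiv2$ and $v\equiv x/\sqrt2$. So $\rho_v(m)\equiv m-\lra{m,x}x$, and
\[ \rho_v(2a+2ze)\equiv2a-2\lra{a,x}x+2ze\equiv F. \]
Since $\rho_v$ is an involution, this is the stated congruence. It shows that $F$ is unimodular modulo $g$, and that $\rho_v$ carries $\ell(\sigma)$ to $\ell(\sigma_0)$.
\end{proof}

\begin{lemma}\label{lem:degree}
The map $f_\sigma=F/g$ has degree $\pm2$.
\end{lemma}
\begin{proof}
If $f_\sigma(x,z)=-a$, then $z=0$ and $\lra{x,a}x=a$. So $-a$ has exactly the two preimages $(\pm a,0)$. At $(a,0)$ the differential is $(y,t)\mapsto(-2y,2t)$, where $y\perp a$, and this is invertible. The involution $(x,z)\mapsto(-x,z)$ leaves $f_\sigma$ unchanged and exchanges the two preimages. It preserves orientation because $n$ is even. So the two local degrees are equal.
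\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degrees}]
The case of odd $n$ is Wood's theorem \cite{Wood}, so let $n$ be even. Lemma \ref{lem:index}, Proposition \ref{prop:independence} and Example \ref{ex:trivial} give $T(\sigma)\perp\lra1\cong M$. By Proposition \ref{prop:euler} and Lemma \ref{lem:degree}, there is a polynomial map of degree $\pm2$. Polynomial maps of every odd degree exist by \cite{Turiel}. Composing these maps gives every non-zero degree, and constant maps have degree zero.
\end{proof}

\begin{remark}\label{rmk:explicit}
The resulting map can be written down and checked directly. Put $w=a+ze$, so that $|w|^2=g$. By Lemma \ref{lem:index},
\[ \beta=\frac{\rho_v(F)-2w}g \]
lies in $M$. Set
\[ f=\beta+\tfrac12\bigl(|\beta|^2-1\bigr)w. \]
The identity $|2w+g\beta|^2=g^2$ says that $\lra{w,\beta}+\frac g4(|\beta|^2-1)=-1$. Hence
\[ |f|^2=|\beta|^2+\bigl(|\beta|^2-1\bigr)\Bigl(\lra{w,\beta}+\tfrac g4\bigl(|\beta|^2-1\bigr)\Bigr)=1. \]
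The same identity shows that $f$ is the reflection of $\rho_v(F)/g$ in the hyperplane $w^\perp$. So $f^*TS^n\cong f_\sigma^*TS^n$, and $\deg f=\pm2$. Removing a denominator by a reflection is the device of Cassels \cite{Cassels}; the role of $v$ is to make it applicable here. Finally, $g^2f=g\rho_v(F)-2\lra{\rho_v(F),w}w$ has polynomial degree at most $10$. By Lemma \ref{lem:units}, $f$ has polynomial degree at most $6$.
\end{remark}

\subsection{Approximation}\label{subsec:approx}
We use the Lie algebra argument by which Pressley and Segal prove the density of polynomial loops \cite[\S3.5]{PS}.

\begin{lemma}\label{lem:gauge}
The uniform closure $\overline\Gamma$ of $\SO(M)$ in $C(S^n,\SO(V))$ contains the identity component.
\end{lemma}
\begin{proof}
Let $\mathfrak h$ be the set of $X\in C(S^n,\so(V))$ such that $\exp(tX)\in\overline\Gamma$ for all $t\in\RR$. By the Trotter product and commutator formulas, $\mathfrak h$ is a closed Lie subalgebra. It contains the constants and is stable under conjugation by $\Or(M)$.

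As $\dim V$ is odd and at least $3$, the adjoint representation of $\SO(V)$ is absolutely irreducible. Hence $\mathfrak h=\so(V)\otimes W$ for a closed subspace $W\subset C(S^n,\RR)$ containing $1$. Taking brackets shows that $W$ is a subalgebra. For every unit vector $u\in M$ and every $X\in\so(V)$, the entries of $\rho_uX\rho_u$ lie in $W$.

Suppose that $W$ does not separate two distinct points $\xi,\xi'$. Then the reflections $\rho_{u(\xi)}$ and $\rho_{u(\xi')}$ induce the same automorphism of $\so(V)$. So they agree up to sign, and they are equal because their determinants agree. Thus $u(\xi')=\pm u(\xi)$ for every polynomial map $u$. Taking $u$ to be the identity gives $\xi'=-\xi$.

Now take for $u$ the composites of a polynomial map $f$ of degree $2$ with all rotations of the source. We find that $f(-\eta)=\pm f(\eta)$ for all $\eta\in S^n$, and the sign is constant by connectedness. But an even self-map of $S^n$ has degree $0$, as $n$ is even, and an odd one has odd degree by Borsuk's theorem. This is a contradiction.

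By the Stone--Weierstrass theorem, $W=C(S^n,\RR)$. So $\overline\Gamma$ contains all exponentials, and these generate the identity component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Let $h\colon S^n\to S^n$ be continuous. By Theorem \ref{thm:degrees}, it is homotopic to a polynomial map $f$. Subdivide the homotopy into steps so short that no point moves to its antipode. Each step is realized by the pointwise rotation in the plane spanned by the old and new values. Hence $h=\gamma f$ for some $\gamma$ in the identity component of $C(S^n,\SO(V))$. By Lemma \ref{lem:gauge}, $\gamma$ is a uniform limit of elements of $\SO(M)$.
\end{proof}

\section{Local indices for quaternionic modules}

From now on $A=\RR[x,y,z]/(x^2+y^2+z^2-1)$ and $\Lambda=\HH\otimes A$. We put
\[ p=x\qi+y\qj+z\qk\in\Lambda. \]
Since $p^2=-1$, the elements $\cos t+p\sin t$ are units of $\Lambda$. The fraction field of $A$ is formally real, so $\HH$ remains a division algebra over it. The $A$-rank of a projective $\Lambda$-module is therefore a multiple $4m$ of four, and we call $m$ its \emph{rank}.

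For a multiplicative set $\Sigma\subset\RR[z]$, a subscript $\Sigma$ denotes localization. We use the sets
\[ \Sigma_0\subset\Sigma_1\subset\Sigma_2\subset\Sigma_3, \]
where $\Sigma_0=\RR^\times$ and $\Sigma_3=\RR[z]\setminus\{0\}$. The set $\Sigma_1$ consists of the polynomials with no real zero, and $\Sigma_2$ of those with no real zero other than $\pm1$.

\subsection{Choosing a section}
We first show that a module of rank one has a section which degenerates only on finitely many fibres of $z$.

\begin{proposition}\label{prop:generic}
If $P$ is a projective $\Lambda$-module of rank one, then $P_{\Sigma_3}$ is free.
\end{proposition}
\begin{proof}
Let $K=\RR(z)$, and let $C\subset\mathbb P^2_K$ be the smooth conic $x^2+y^2=(1-z^2)t^2$. Then $\operatorname{Spec}A_{\Sigma_3}=C\setminus\{\infty\}$, where $\infty$ has residue field $K(\iota)$. Extend $P_{\Sigma_3}$ to a vector bundle $\mathcal E$ of rank $4$ on $C$ by choosing an $\HH$-stable lattice at $\infty$.

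The Harder--Narasimhan filtration of $\mathcal E_{\bar K}$ is canonical, so it is defined over $K$ and stable under $\HH$. It is trivial, because $\HH\otimes K(C)$ is a division algebra. By Grothendieck's splitting theorem, $\mathcal E_{\bar K}\cong\mathcal O(b)^4$ for some $b\in\Z$.

The field $K(\iota)$ splits $\HH$. So the fibre of $\mathcal E$ at $\infty$ has an $\HH$-equivariant quotient of dimension $2$ over $K(\iota)$. Replacing $\mathcal E$ by the kernel of the map to this quotient lowers the degree by $4$, and hence lowers $b$ by $1$. Twisting by $\mathcal O(\infty)$ raises $b$ by $2$. We may thus assume $b=0$.

Then $\mathcal E=H^0(C,\mathcal E)\otimes_K\mathcal O_C$. The four-dimensional space $H^0(C,\mathcal E)$ is free of rank one over the division algebra $\HH\otimes K$, and the claim follows.
\end{proof}

\subsection{Reduction to local indices}
Let $\Sigma$ be one of $\Sigma_0,\Sigma_1,\Sigma_2$, and let $\pi\in\RR[z]\setminus\Sigma$ be monic and irreducible, with a root $c\in\CC$. The ring
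\[ B=A_\Sigma/\pi=\RR(c)[x,y]/(x^2+y^2+c^2-1) \]
is a domain. So $\fp=\pi A_\Sigma$ is a prime of height one. Write $\kappa$ for the fraction field of $B$.

Call a projective ideal of $\Lambda_\Sigma$ \emph{elementary at $\pi$} if its localization at $\fp$ is a maximal left ideal, and its localizations at all other height one primes are the unit ideal. By Lemma \ref{lem:reflexive}, elementary ideals correspond to maximal left ideals of $\HH\otimes\kappa$.

If $c\in(-1,1)$, then $\kappa$ is formally real. So $\HH\otimes\kappa$ is a division algebra, and the only elementary ideal is the principal ideal $\pi\Lambda_\Sigma$.

In all other cases we will exhibit an isomorphism $\HH\otimes\kappa\cong\mathrm M_2(\kappa)$. The elementary ideals are then
\[ I_L=\{\lambda\in\Lambda_\Sigma:\lambda L=0\},\qquad L\subset\kappa^2\text{ a line}. \]

\begin{definition}
Let $\Gamma\subset\GL_2(\kappa)$ be the image of $\Lambda_\Sigma^\times$. The \emph{local index} of $I_L$ is the $\Gamma$-orbit of $L$.
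\end{definition}

\begin{lemma}\label{lem:principal}
Suppose that some $q\in\Lambda$ satisfies $\Nm(q)\in\RR^\times\pi$, and that $\Gamma$ is transitive on lines. Then all elementary ideals at $\pi$ are principal.
\end{lemma}
\begin{proof}
Modulo $\pi$, the element $q$ has determinant zero, so it kills a line $L$. Thus $\Lambda_\Sigma q\subset I_L$. Both ideals have colength $2$ at $\fp$ and colength $0$ at the other height one primes. So they are equal, by Lemma \ref{lem:reflexive}. For $\gamma\in\Lambda_\Sigma^\times$ we have $I_{\gamma L}=I_L\gamma^{-1}=\Lambda_\Sigma q\gamma^{-1}$.
\end{proof}

\begin{lemma}\label{lem:devissage}
Let $0\le s\le2$. Suppose that all elementary ideals of $\Lambda_{\Sigma_s}$ at all irreducible $\pi\in\Sigma_{s+1}\setminus\Sigma_s$ are principal. If $P$ is projective of rank one and $P_{\Sigma_{s+1}}$ is free, then $P_{\Sigma_s}$ is free.
\end{lemma}
\begin{proof}
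Clearing denominators, we identify $P_{\Sigma_s}$ with an ideal $I\subset\Lambda_{\Sigma_s}$ which contains an element of $\Sigma_{s+1}$. We induct on the sum of the colengths of $I$ at the height one primes. If the sum is zero, then $I=\Lambda_{\Sigma_s}$ by Lemma \ref{lem:reflexive}.

Otherwise $I$ has positive colength at some $\pi\in\Sigma_{s+1}\setminus\Sigma_s$. So $I$ lies in an elementary ideal $I'$ at $\pi$, and $I'=\Lambda_{\Sigma_s}q$ by hypothesis. The ideal $Iq^{-1}\subset\Lambda_{\Sigma_s}$ is isomorphic to $I$, and its cokernel is isomorphic to $I'/I$. So it contains an element of $\Sigma_{s+1}$ and has smaller total colength.
\end{proof}

\subsection{Non-real fibres}

\begin{proposition}\label{prop:nonreal}
Let $\Sigma=\Sigma_0$ and $c\notin\RR$. Then all elementary ideals at $\pi$ are principal.
\end{proposition}
\begin{proof}
The element $q=z-\operatorname{Re}c-\qk\operatorname{Im}c$ has norm $\pi$. By Lemma \ref{lem:principal}, it remains to prove transitivity.

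Choose $r\in\CC^\times$ with $r^2=1-c^2$, and put $u=(x+\iota y)/r$. Then $B=\CC[u,u^{-1}]$. Under \eqref{eq:matrices} we have $\Lambda/\pi=\mathrm M_2(B)$ and
\[ p=\iota\begin{pmatrix}c&ru\\ ru^{-1}&-c\end{pmatrix}. \]
Let $G_0=\SL_2(\CC)$ be the group of constant matrices, and let $G_1$ be its conjugate by $\operatorname{diag}(u,1)$. The one-parameter subgroups $\exp(t\qk)$ and $\exp(tp)$, $t\in\RR$, lie in $\Gamma\cap G_1$.

Consider the real Lie algebra generated by $\qk$ and $p$. It contains $[\qk,[\qk,p]]=-4(p-c\qk)$, and hence $c\qk$. Since $c\notin\RR$, it contains $\CC\qk$. Bracketing $p-c\qk$ once and twice with $\CC\qk$ gives all off-diagonal elements of the Lie algebra of $G_1$. So the two one-parameter subgroups generate $G_1$, and $G_1\subset\Gamma$.

In particular $\Gamma$ contains the constant diagonal matrices of determinant one. Together with $\SU(2)$ these generate $G_0$, so $G_0\subset\Gamma$.

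A product of Weyl elements of $G_0$ and $G_1$ is $\operatorname{diag}(u,u^{-1})$. Conjugating the elementary matrices of $G_0$ and $G_1$ by its powers gives the elementary matrices with entry $\lambda u^m$, for all $\lambda\in\CC$ and $m\in\Z$. As $B$ is Euclidean, these generate $\SL_2(B)$, which is transitive on lines.
\end{proof}

\subsection{Real fibres}
Inverting $\Sigma_1$ creates many new units. We use them to produce transvections on the real fibres.

\begin{lemma}\label{lem:transvections}
Suppose that $\Sigma\supset\Sigma_1$, and that $q\in\Lambda$ has norm $\varepsilon\pi$ with $\varepsilon\in\RR^\times$. Then for every $Y\in\HH_0\otimes A$, the reduction of $1+\bar qYq$ modulo $\pi$ lies in $\Gamma$.
\end{lemma}
\begin{proof}
First let $Y=\gamma X\gamma^{-1}$, with $X\in\HH_0$ and $\gamma\in\Lambda^\times$. The element
\[ 1+\bar qYq=q^{-1}(1+\varepsilon\pi Y)q \]
has norm $1+\varepsilon^2\pi^2\Nm(X)\in\Sigma_1$, so it is a unit of $\Lambda_\Sigma$. Since $q\bar q\equiv0$, the map $Y\mapsto1+\bar qYq$ takes sums to products modulo $\pi$. It therefore suffices to show that the additive span $\mathfrak a$ of the elements $\gamma X\gamma^{-1}$ is $\HH_0\otimes A$.

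The group $\mathfrak a$ is a real subspace stable under conjugation by $\Lambda^\times$. The group $\HH^\times$ acts absolutely irreducibly on $\HH_0$. So $\mathfrak a=\HH_0\otimes W$ for a subspace $W\subset A$ containing $1$. We have $(1\pm p)^{-1}=(1\mp p)/2$ and
\[ (1+p)Y(1-p)-(1-p)Y(1+p)=2[p,Y]. \]
Hence $[p,\mathfrak a]\subset\mathfrak a$. The formulas $[p,\qi]=2z\qj-2y\qk$ and $[p,\qk]=2y\qi-2x\qj$ now show that $W$ is stable under multiplication by $x$, $y$ and $z$. Thus $W=A$.
\end{proof}

\begin{proposition}\label{prop:poles}
Let $\Sigma=\Sigma_1$ and $c=\pm1$. Then all elementary ideals at $\pi$ are principal.
\end{proposition}
\begin{proof}
The element $q=p-c\qk$ has norm $-2c\pi$, so again we need only prove transitivity. Setting $y=\iota x$ identifies $B$ with $\RR+x\CC[x]$ and $\kappa$ with $\CC(x)$. Under \eqref{eq:matrices}, $q$ reduces to $2\iota xE$, where $E=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$.

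We claim that $1+x\CC[x]E\subset\Gamma$. For $Y=b\qi+b'\qj$ we have $\bar qYq\equiv4x^2(\iota b-b')E$. So Lemma \ref{lem:transvections} gives $1+x^2\CC[x]E\subset\Gamma$. Moreover
\[ (\cos t+p\sin t)(\cos t-c\qk\sin t)\equiv1+2\iota\sin t\,e^{-\iota ct}\,xE. \]
The coefficients of $xE$ here trace out a circle, which generates $\CC$ as an additive group. This proves the claim.

A line is spanned by a column $(f_1,f_2)$ of coprime polynomials. Let $m$ be the larger of their degrees, and suppose $m>0$. Applying an element of $\SU(2)$, we arrange that $\deg f_1<\deg f_2=m$. Then $f_1\ne0$ by coprimality. By the claim, we may subtract $\lambda x^{m-\deg f_1}f_1$ from $f_2$ for any $\lambda\in\CC$, and a suitable $\lambda$ lowers $m$. Repeating this, we reach a constant line, and $\SU(2)$ is transitive on constant lines.
\end{proof}

\begin{proposition}\label{prop:pointless}
Let $\Sigma=\Sigma_2$ and let $c$ be real with $|c|>1$. Then all elementary ideals at $\pi$ are principal.
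\end{proposition}
\begin{proof}
Put $r=\sqrt{c^2-1}$. The element $q=p-c\qk-r$ has norm $-2c\pi$, so we need only prove transitivity.

Let $U=B\otimes_\RR\CC=\CC[u,u^{-1}]$, where $u=(x+\iota y)/r$. It is a free $B$-module with basis $1,\iota$. Let $\tau$ be complex conjugation on the second factor. Its ring of invariants is $B$, and $\tau(u)=-u^{-1}$. Let $\HH$ act $B$-linearly on $U$ by
\[ \qi=u^{-1}\tau,\qquad\qj=\iota u^{-1}\tau,\qquad\qk=\iota. \]
This identifies $\HH\otimes\kappa$ with $\operatorname{End}_\kappa(U\otimes_B\kappa)$. The element $x\qi+y\qj$ acts as $r\tau$, and $p$ acts as $c\iota+r\tau$.

The group $\Gamma$ contains the following operations on $f\in U$.
\begin{enumerate}
\item[(a)] $f\mapsto\alpha f+\beta u^{-1}\tau f$, for $(\alpha,\beta)\in\CC^2\setminus\{0\}$. These come from $\HH^\times$.
\item[(b)] The map $\tau$, and hence multiplication by powers of $u$. Indeed $\Nm(x\qi+y\qj)=1-z^2\in\Sigma_2$, and $\qi\tau=u^{-1}$.
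\item[(c)] $f\mapsto f+\beta\tau f$, for $\beta\in\CC$ with $|\beta|\ne1$. In the basis $1,\iota$, the operators $\qk$ and $p$ are constant matrices generating the Lie algebra $\RR\iota+\RR\tau+\RR\iota\tau=\mathfrak{sl}_2(\RR)$. So $\exp(t\qk)$ and $\exp(tp)$ generate $\SL_2(\RR)$. With $\tau$ and the real scalars we obtain $\GL_2(\RR)$, which contains the stated maps.
\item[(d)] $f_1+\iota f_2\mapsto(f_1+bf_2)+\iota f_2$, for $b\in B$, where $f_1,f_2\in B$. Indeed $q$ acts as $r(\tau-1)$ and $\bar q$ as $-r(\tau+1)$. So $\bar q(b\qk)q$ sends $f_1+\iota f_2$ to $-4r^2bf_2$, and Lemma \ref{lem:transvections} applies.
\end{enumerate}

Every line has the form $\kappa f$ with $0\ne f=\sum a_ju^j\in U$. Call the difference of the largest and smallest exponents in $f$ its \emph{width}. We show by induction on the width that $\kappa f$ lies in the orbit of $\kappa\cdot1$. For width zero this follows from (a) and (b).

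Suppose that the width is $2m+1$. By (b), we may assume that the extreme exponents are $-m-1$ and $m$. Then $u^{-1}\tau f$ has the same extreme exponents. An operation (a) with $\alpha=1$ removes the term in $u^m$ and lowers the width.

Suppose that the width is $2m>0$. We may assume that the extreme exponents are $\pm m$. The coefficient of $u^m$ in $\tau f$ is $(-1)^m\bar a_{-m}$. If $|a_m|\ne|a_{-m}|$, then an operation (c) removes the term in $u^m$ and lowers the width.

If $|a_m|=|a_{-m}|$, multiply $f$ by a complex constant so that $a_m=(-1)^m\bar a_{-m}$. Write $f=f_1+\iota f_2$ with $f_1,f_2\in B$. Then $f_2=(f-\tau f)/2\iota$ has no terms in $u^{\pm m}$. If $f_2=0$, then $\kappa f=\kappa\cdot1$. Otherwise $f_2$ has extreme exponents $\pm m'$ with $m'<m$. Put
\[ b=\lambda u^{m-m'}+\tau(\lambda u^{m-m'})\in B, \]
and choose $\lambda\in\CC$ so that $f_1+bf_2$ has no term in $u^m$. Being $\tau$-invariant, it has no term in $u^{-m}$ either. So (d) lowers the width.
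\end{proof}

\subsection{Freeness}\label{subsec:free}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Suppose first that $P$ has rank one. By Proposition \ref{prop:generic}, $P_{\Sigma_3}$ is free. We apply Lemma \ref{lem:devissage} three times. For $s=2$, its hypothesis holds by Proposition \ref{prop:pointless} and the observation on $c\in(-1,1)$. For $s=1$ it holds by Proposition \ref{prop:poles}, and for $s=0$ by Proposition \ref{prop:nonreal}. So $P$ is free.

Now let $P$ have rank $m\ge2$. Choose a finite-dimensional real subspace $H\subset\operatorname{Hom}_\Lambda(P,\Lambda)$ which generates it over $A$. At a complex point of $\operatorname{Spec}A$, Morita equivalence identifies the fibre of $\operatorname{Hom}_\Lambda(P,\Lambda)$ with $\operatorname{Hom}(\CC^{2m},\CC^2)$, and $H\otimes\CC$ surjects onto this fibre. The non-surjective maps have codimension $2m-1>2=\dim A$. So the elements of $H\otimes\CC$ which fail to be surjective at some point lie in a proper Zariski closed subset. As $H$ is Zariski dense in $H\otimes\CC$, there is a surjection $P\to\Lambda$. It splits, and we conclude by induction on $m$.
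\end{proof}

\section{Sums of squares on the two-sphere}\label{sec:squares}

We deduce Theorem \ref{thm:four} from Theorem \ref{thm:free} in the way that Hurwitz deduced Lagrange's theorem from the principality of quaternionic ideals. We use two classical results.
\begin{enumerate}
\item In a function field of one variable over $\RR$ which is not formally real, $-1$ is a sum of two squares (Witt \cite{Witt}). Such a field therefore splits $\HH$.
\item The field $\RR(s,t)$ contains a sum of squares which is not a sum of three squares (Cassels--Ellison--Pfister \cite{CEP}).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Let $0\ne f\in A$ be non-negative on $S^2$. For each height one prime $\fp$, with valuation $v_\fp$, we construct an ideal $I_\fp\subset\Lambda_\fp$ of colength $2v_\fp(f)$.

Suppose that the residue field of $\fp$ is formally real. By Artin's theorem, $f$ is a sum of squares in the fraction field of $A$, so $v_\fp(f)$ is even. We take $I_\fp=\fp^{v_\fp(f)/2}\Lambda_\fp$.

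Otherwise the residue field splits $\HH$, by (1). So every simple $\Lambda_\fp$-module has length $2$ over $A_\fp$. We obtain $I_\fp$ from $\Lambda_\fp$ by passing $v_\fp(f)$ times to a maximal submodule.

By Lemma \ref{lem:reflexive}, the $I_\fp$ are the localizations of a projective ideal $I\subset\Lambda$. By Theorem \ref{thm:free}, $I=\Lambda q$ for some $q$. Comparing colengths shows that $\Nm(q)$ and $f$ have the same divisor. By Lemma \ref{lem:units}, $f=\lambda\Nm(q)$ with $\lambda\in\RR^\times$, and $\lambda>0$ because $f$ is non-negative. Thus $f=\Nm(\sqrt\lambda\,q)$ is a sum of four squares.

The fraction field of $A$ is isomorphic to $\RR(s,t)$. Clearing denominators in (2) shows that three squares do not always suffice.
\end{proof}

\begin{corollary}\label{cor:ternary}
Let $f\in\RR[x,y,z]$ be a non-negative form. For all sufficiently large $N$, the form $(x^2+y^2+z^2)^Nf$ is a sum of eight squares of forms.
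\end{corollary}
\begin{proof}
Write $f=\Nm(q)$ in $A$, and split $q=q_++q_-$ into its even and odd parts. Averaging over the antipodal map gives $f=\Nm(q_+)+\Nm(q_-)$. Let $D$ be large. Multiply by $p$ whichever of $q_\pm$ has parity different from that of $D$; this does not change its norm. Both elements are then restrictions of quaternionic forms $Q_\pm$ of degree $D$. With $N=D-\frac12\deg f$, homogeneity gives
\[ (x^2+y^2+z^2)^Nf=\Nm(Q_+)+\Nm(Q_-).\qedhere \]
\end{proof}

\appendix
\section{Standard facts}

\subsection{Degrees and units}
The \emph{polynomial degree} of an element of $A_n$ is the least degree of a polynomial representing it.

\begin{lemma}\label{lem:units}
For $n\ge1$, polynomial degree is additive on products of non-zero elements of $A_n$. In particular $A_n$ is a domain and $A_n^\times=\RR^\times$.
\end{lemma}
\begin{proof}
The associated graded ring is $\RR[x_1,\dots,x_n,z]/(x_1^2+\dots+x_n^2+z^2)$, which is a domain.
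\end{proof}

\subsection{Projective ideals}
Colengths below are lengths over the discrete valuation ring $A'_\fp$.

\begin{lemma}\label{lem:reflexive}
Let $A'$ be a localization of $A_2$, and let $\Lambda'=\HH\otimes A'$.
\begin{enumerate}
\item For each height one prime $\fp$, let $I_\fp\subset\Lambda'_\fp$ be an ideal of finite colength, equal to $\Lambda'_\fp$ for almost all $\fp$. Then $I=\bigcap_\fp I_\fp$ is the unique projective ideal of $\Lambda'$ with these localizations.
\item For $0\ne q\in\Lambda'$, the ideal $\Lambda'_\fp q$ has colength $2v_\fp(\Nm(q))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The ring $A'$ is a regular domain of dimension at most two. By \cite[VII, \S4]{Bourbaki}, $I$ is the unique reflexive $A'$-lattice with the given localizations. Over such a ring, a finitely generated module is reflexive if and only if it is projective. It remains to pass from $A'$ to $\Lambda'$. If $s$ is an $A'$-linear section of a $\Lambda'$-linear surjection onto $I$, then
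\[ \tfrac14\sum_{h\in\{1,\qi,\qj,\qk\}}hsh^{-1} \]
is a $\Lambda'$-linear section.

(2) Right multiplication by $q$ has determinant $\Nm(q)^2$.
\end{proof}

\end{document}
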